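\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Om{\Omega}
\def\la{\lambda}
\def\ep{\epsilon}
\def\ga{\gamma}
\def\de{\delta}
\def\na{\nabla}
\def\pa{\partial}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cC{\mathcal C}
\def\cS{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Infinitely many solutions in low dimensions]{Infinitely many solutions for quasilinear elliptic equations involving critical growth in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<N$, $p^*=Np/(N-p)$, and let $\Om\subset\R^N$ be any smooth bounded domain. The problem
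\[
-\Delta_pu=|u|^{p^*-2}u+\la|u|^{p-2}u\ \text{ in }\Om,\qquad u=0\ \text{ on }\pa\Om,
\]
is known to have infinitely many solutions when $\la>0$ and $N>p^2+p$. We lower the dimension to $N\ge p^2$ for almost every $\la>0$ outside the spectrum of the $p$-Laplacian, in particular for almost every $\la$ below the first eigenvalue. The energies of the solutions tend to infinity, while their $L^p$ norms tend to zero. The proof rests on a sharp Sobolev inequality for chains of bubbles with alternating signs, which is uniform in the length of the chain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $1<p<N$, let $q=p^*=Np/(N-p)$, and let $\Om\subset\R^N$ be a smooth bounded domain. This paper is concerned with the Brezis--Nirenberg problem for the $p$-Laplacian,
\begin{equation}\label{1.1}
\begin{cases}
-\Delta_pu=|u|^{q-2}u+\la|u|^{p-2}u,&\text{in }\Om,\\
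u=0,&\text{on }\pa\Om,
\end{cases}
\end{equation}
where $\la>0$ and $\Delta_pu=\dv(|\na u|^{p-2}\na u)$. Its solutions are the critical points of
\[
I_\la(u)=\frac1p\int_\Om\big(|\na u|^p-\la|u|^p\big)-\frac1q\int_\Om|u|^q,\qquad u\in W_0^{1,p}(\Om).
\]
We write $\sigma_p$ for the set of Dirichlet eigenvalues of $-\Delta_p$ in $\Om$. It is a closed set whose least element $\la_1$ is positive.

If $N\ge p^2$ and $0<\la<\la_1$, then (\ref{1.1}) has a positive solution. This is due to Brezis and Nirenberg \cite{BN} for $p=2$, and to Egnell \cite{Eg} and Guedda and V\'eron \cite{GV} in general. Degiovanni and Lancelotti \cite{DL} found a nontrivial solution when $N\ge p^2$ and $\la\notin\sigma_p$.

Since $I_\la$ is even, one expects infinitely many solutions. Devillanova and Solimini \cite{DS} proved this for $p=2$ and $N\ge7$, and Cao, Peng and Yan \cite{CPY} for $N>p^2+p$. Yan and Yang \cite{YY} ($p=2$) and Wang and Xiang \cite{WX} ($1<p<N$) allowed an additional Hardy--Sobolev term, under the same restriction on the dimension. All these works use the subcritical problem
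\begin{equation}\label{1.2}
\begin{cases}
-\Delta_pu=|u|^{q-2-\ep}u+\la|u|^{p-2}u,&\text{in }\Om,\\
u=0,&\text{on }\pa\Om,
\end{cases}
\end{equation}
or its analogue with the Hardy--Sobolev term. The functional of (\ref{1.2}) is
\[
I_{\la,\ep}(u)=\frac1p\int_\Om\big(|\na u|^p-\la|u|^p\big)-\frac1{q-\ep}\int_\Om|u|^{q-\ep}.
\]
They show that bounded sequences of solutions converge strongly as $\ep\to0$. The condition $N>p^2+p$ enters at this point, and for $p=2$ such compactness is known to fail when $N\le6$.

This leaves the range $p^2\le N\le p^2+p$, which for $p=2$ consists of the dimensions $4$, $5$ and $6$. On general domains, the results we know of in this range give finitely many solutions: see \cite{DS2,CW,CSZ} for $p=2$, Mercuri and Perera \cite{MP} for $1<p<N$, and the recent discussion in \cite{LVWW}. Infinitely many solutions in low dimensions have been obtained with the help of symmetry, for instance by Fortunato and Jannelli \cite{FJ} and, in the three-dimensional ball, by Sun, Wei and Yang \cite{SWY}.

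We treat this range on arbitrary smooth domains. In place of strong convergence we use the following weaker property. Here and below $\|u\|=\|\na u\|_p$.

\begin{thm}\label{thm1}
Suppose that $N\ge p^2$, $\la>0$ and $\la\notin\sigma_p$. Let $u_n\ne0$ solve (\ref{1.2}) with $\ep=\ep_n\ge0$, where $\ep_n\to0$ and $\sup_n\|u_n\|<\infty$. Then a subsequence of $u_n$ converges weakly to a nontrivial solution of (\ref{1.1}).
\end{thm}

Our main result is the following.

\begin{thm}\label{thm2}
Suppose that $N\ge p^2$. For almost every $\la\in(0,\infty)\setminus\sigma_p$, equation (\ref{1.1}) has infinitely many solutions. More precisely, it has solutions $u_n$ such that
\[
I_\la(u_n)\to\infty\qquad\text{and}\qquad\int_\Om|u_n|^p\to0 .
\]
\end{thm}

Thus, up to a null set of parameters, the hypotheses under which \cite{BN,Eg,GV,DL} find one solution already give infinitely many. For $p=2$ the theorem covers almost every $\la>0$ in all dimensions $N\ge4$.

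We do not know how to remove the null set, and we do not treat the Hardy--Sobolev term of \cite{WX}. The bound $N\ge p^2$ is sharp in Theorem \ref{thm1}. Indeed, if $N<p^2$, $\Om$ is a ball and $\la$ is small, then (\ref{1.1}) has no positive radial solution \cite{BN,Eg}, so the radial ground states of (\ref{1.2}) tend weakly to zero.

Without strong convergence, the weak limits coming from different minimax levels might all coincide. We tell them apart by their $L^p$ norms. Let $E$ be the energy of one Aubin--Talenti bubble. For large $m=2^n$ we construct a minimax level which stays within $o(1)$ of $mE$ for all $\la$ in a fixed interval. Its derivative in $\la$ is then small for most $\la$, and this derivative bounds the $L^p$ norm of a solution of (\ref{1.2}). The weak limit is therefore small in $L^p$, and it is not zero by Theorem \ref{thm1}.

The main step is the lower bound for this level. A degree argument forces every admissible family to contain a function which carries $m$ lumps of equal strength and alternating sign on a line. For such functions we prove the sharp inequality $\|u\|^p\ge mS^{N/p}$, with remainder terms, where $S$ is the Sobolev constant. To do so we cut $\R^N$ into $m$ slabs and use in each slab the flux of its own lump. Because the signs alternate, these fluxes fit together. The equation is never linearized. Nor do we need a description of sign-changing Palais--Smale sequences, which is incomplete for $p\ne2$ (see \cite{Me}).

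Several ingredients are borrowed. The approximation (\ref{1.2}) and the use of a local Pohozaev identity follow \cite{DS,CPY,WX}. The normalization by the $L^p$ norm in the proof of Theorem \ref{thm1} is in the spirit of Druet \cite{Dr}. Differentiating a minimax level in a parameter is Struwe's monotonicity trick \cite{St,Je}. Bubbles of alternating sign occur in the symmetric solutions of \cite{FJ}. The binary trees of spheres in Section 3 are classical cycles in configuration spaces \cite{Co}, and similar trees are used in Gromov's waist theorem \cite{Gr}. For $\la>\la_1$ we use a variant of the linking over cones in \cite{DL}.

Section 2 contains the inequality for chains, and Section 3 the construction of the minimax levels. The two theorems are proved in Section 4. Two estimates for the equation $-\Delta_pw=g$ are proved in Appendix A, and a linking lemma in Appendix B.

As to notation, functions in $W_0^{1,p}(\Om)$ are extended by zero, and integrals without a domain are over $\R^N$. We put $u_\pm=\max\{\pm u,0\}$, $r'=r/(r-1)$, and
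\[
\ga=\frac{N-p}{p-1},\qquad M=S^{N/p},\qquad E=\frac MN=\frac Mp-\frac Mq,
\]
where $S$ is the best constant in $S\|u\|_q^p\le\|\na u\|_p^p$. Let $U(y)=c_{N,p}(1+|y|^{p'})^{-(N-p)/p}$ be the extremal with $\int|\na U|^p=\int U^q=M$. Note that $U^{q-1}\in L^1(\R^N)$. For a function $\varphi$ we write $\varphi_{z,\mu}=\mu^{-N/q}\varphi((\cdot-z)/\mu)$. The field
\[
K(y)=-\frac{y}{|\mathbb S^{N-1}|\,|y|^N}
\]
satisfies $-\dv K=\de_0$, and there is $\kappa>0$ such that
\begin{equation}\label{1.3}
\int_{\{y_1>\rho\}}|K|^{p'}=\kappa\rho^{-\ga}\qquad\text{for all }\rho>0 .
\end{equation}
Homology is taken with coefficients in $\Z_2$.

\section{Integral estimates}

In this section the constants $C$ depend only on $N$, $p$ and $\Om$. In particular they do not depend on $m$. Put $C_0=2+2^{1+\ga}(1+\diam\Om)^\ga$, and let $L\ge4$ be given by Lemma \ref{lemA1} with $\eta=\kappa/(2C_0)$.

For $m\ge2$, let $\cC_m$ be the set of $x=(x_1,\dots,x_m)$ with
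\[
x_i=(a_i,x')\in\R\times\R^{N-1},\qquad a_1<\dots<a_m .
\]
We regard $\cC_m$ as an open subset of $\R^{m+N-1}$. For $x\in\cC_m$ put $\ell_i=a_{i+1}-a_i$, $\ell_0=\ell_m=\infty$, and
\[
d_i=\min\Big\{\ell_{i-1},\ell_i,\frac1m\Big\},\qquad r_i=\frac{d_i}{2L},\qquad B_i=B(x_i,r_i),\qquad G=\R^N\setminus\bigcup_{i=1}^mB_i .
\]
The larger balls $B(x_i,d_i/2)$ are pairwise disjoint. Let $s_i=(-1)^{i-1}$. We say that $u\in W_0^{1,p}(\Om)$ is \emph{balanced at} $x$ if there is a number $Q$ such that, for $1\le i\le m$,
\begin{equation}\label{2.1}
\int_{B_i}(s_iu)_+^q=M,\qquad\int_{B_i}(y-x_i)(s_iu)_+^q\,dy=0,\qquad\int_{B_i}(s_iu)_+^{q-1}=Q .
\end{equation}
Define the excess
\[
H(u)=\frac1p\big(\|u\|^p-mM\big).
\]
The aim of this section is the following estimate.

\begin{prop}\label{prop2.1}
{\rm(i)} If $u$ is balanced at $x\in\cC_m$, then $H(u)\ge0$ and
\[
\int_G|u|^q\le\int|u|^q-mM\le CH(u)^{q/p}.
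\]

{\rm(ii)} Let $u_n$ be balanced at a point of $\cC_{m_n}$, where $m_n\to\infty$, and let $H(u_n)\le1$. Then, along a subsequence, $u_n\to v$ in $L^p(\Om)$, where $v\in W_0^{1,p}(\Om)$ and $\|v\|^p\le p\lim H(u_n)$.
\end{prop}

The proof is by convex duality, with the following test field.

\begin{lem}\label{lem2.2}
Let $u$ be balanced at $x\in\cC_m$, and put $g_i=(s_iu)_+^{q-1}\mathbf 1_{B_i}$. There is $Z\in L^{p'}(\R^N;\R^N)$ such that $-\dv Z=\sum_is_ig_i$ and
\begin{equation}\label{2.2}
Q^{p'}m^\ga+\int_G|Z|^{p'}\le C\Big(mM-\int|Z|^{p'}\Big).
\end{equation}
Moreover, $|Z(y)|\le CQ\,d^{1-N}$ whenever $d=\min_i|y-x_i|\ge1/m$.
\end{lem}

\begin{proof}
Each $B_i$ meets $\Om$, so $\sum_{i=1}^{m-1}\ell_i\le1+\diam\Om$. By Jensen's inequality,
\[
\sum_{i=1}^{m-1}\ell_i^{-\ga}\ge(m-1)^{1+\ga}(1+\diam\Om)^{-\ga}.
\]
Hence
\begin{equation}\label{2.3}
\sum_{i=1}^md_i^{-\ga}\le2\sum_{i=1}^{m-1}\ell_i^{-\ga}+m^{1+\ga}\le C_0\sum_{i=1}^{m-1}\ell_i^{-\ga}.
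\end{equation}

Let $w_i\in\mathcal D^{1,p}(\R^N)$ solve $-\Delta_pw_i=g_i$. Put
\[
b_i=M-\int|\na w_i|^p,\qquad X_i=Q^{p'}(d_i/2)^{-\ga}.
\]
By (\ref{2.1}) and Lemma \ref{lemA2}, $b_i\ge0$ and $\int_{\R^N\setminus B_i}|\na w_i|^p\le C(b_i+X_i)$. Lemma \ref{lemA1} gives a field $Z_i$ with $-\dv Z_i=g_i$, which equals $|\na w_i|^{p-2}\na w_i$ in $B_i$ and $QK(\cdot-x_i)$ outside $B(x_i,d_i/2)$, and which satisfies
\begin{equation}\label{2.4}
\int|Z_i|^{p'}\le M-b_i+\eta X_i .
\end{equation}
Subtracting the integral over $B_i$, we also get
\begin{equation}\label{2.5}
\int_{\R^N\setminus B_i}|Z_i|^{p'}\le C(b_i+X_i).
\end{equation}

The hyperplanes $\{y_1=(a_i+a_{i+1})/2\}$ cut $\R^N$ into slabs $\Pi_i\supset B(x_i,d_i/2)$, the first and the last being half-spaces. Define $Z=s_iZ_i$ in $\Pi_i$. On the hyperplane between $\Pi_i$ and $\Pi_{i+1}$, the fields $K(\cdot-x_i)$ and $K(\cdot-x_{i+1})$ have opposite normal components. Since $s_{i+1}=-s_i$ and $Q$ does not depend on $i$, the normal component of $Z$ has no jump there. Thus $-\dv Z=\sum s_ig_i$ in $\R^N$. The pointwise bound is clear.

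For $i<m$, the complement of $\Pi_i$ contains a half-space at distance $\ell_i/2$ from $x_i$. By (\ref{1.3}), (\ref{2.4}), (\ref{2.3}) and the choice of $\eta$,
\[
\int|Z|^{p'}\le\sum_{i=1}^m(M-b_i+\eta X_i)-\kappa Q^{p'}\sum_{i=1}^{m-1}(\ell_i/2)^{-\ga}\le mM-\sum_{i=1}^m(b_i+\eta X_i).
\]
Together with (\ref{2.5}) and $X_i\ge Q^{p'}m^\ga$, this gives (\ref{2.2}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2.1}]
(i) Let $Z$ be as in Lemma \ref{lem2.2} and write $H=H(u)$. By Young's inequality,
\[
D:=\frac1p|\na u|^p-Z\cdot\na u+\frac1{p'}|Z|^{p'}\ge0,\qquad|\na u|^p\le C\big(D+|Z|^{p'}\big).
\]
Since $\int Z\cdot\na u=\sum_i\int g_is_iu=mM$, we have the identity
\begin{equation}\label{2.6}
H=\int D+\frac1{p'}\Big(mM-\int|Z|^{p'}\Big).
\end{equation}
Both terms on the right are nonnegative, by (\ref{2.2}). So $H\ge0$ and
\begin{equation}\label{2.7}
Q^{p'}m^\ga+\int D+\int_G|Z|^{p'}+\int_G|\na u|^p\le CH .
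\end{equation}

The annuli $A_i=B(x_i,2r_i)\setminus B_i$ are disjoint subsets of $G$. Extend $u$ from $A_i$ to $B_i$, after subtracting its mean over $A_i$ and then adding it back. By the Poincar\'e inequality and scaling, this yields a compactly supported $\bar u\in W^{1,p}(\R^N)$ with $\bar u=u$ in $G$ and
\begin{equation}\label{2.8}
\int|\na\bar u|^p\le CH,\qquad\int_G|u|^q\le\int|\bar u|^q\le CH^{q/p}.
\end{equation}

Put $v_i=(s_iu)_-$. Since
\[
\int|u|^q-mM=\int_G|u|^q+\sum_i\int_{B_i}v_i^q,
\]
it remains to bound the last sum. Take $\zeta\in C_0^\infty(B(x_i,2r_i))$ with $0\le\zeta\le1$, $\zeta=1$ in $B_i$ and $\|\na\zeta\|_N\le C$. We have $\frac1p|\na v_i|^p\le D-s_iZ\cdot\na v_i$ almost everywhere. Also $\int Z\cdot\na(\zeta v_i)=0$, because $g_iv_i=0$. Therefore
\[
\frac1p\int\zeta|\na v_i|^p\le\int\zeta D+s_i\int v_iZ\cdot\na\zeta\le\int\zeta D+C\|Z\|_{L^{p'}(A_i)}\|u\|_{L^q(A_i)} .
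\]
The Sobolev inequality for $\zeta v_i$ now gives
\[
\int_{B_i}v_i^q\le C\Big(\int_{B(x_i,2r_i)}D+\int_{A_i}|Z|^{p'}\Big)^{q/p}+C\int_{A_i}|u|^q .
\]
We sum over $i$ and use $q>p$, (\ref{2.7}) and (\ref{2.8}). This proves (i).

(ii) The union of the balls $B_i$ has measure at most $Cm_n^{1-N}$. By (i), (\ref{2.8}) and H\"older's inequality,
\[
\int|u_n-\bar u_n|^p\le Cm_n^{p/q}\,m_n^{(1-N)p/N}=Cm_n^{1-p}\to0 .
\]
The functions $\bar u_n$ are bounded in $W^{1,p}(\R^N)$ and supported in a fixed ball. So we may assume that $\bar u_n\rightharpoonup v$ in $W^{1,p}(\R^N)$, that $u_n\to v$ in $L^p$, and that $H(u_n)$ converges. As $v=0$ outside the smooth domain $\Om$, we have $v\in W_0^{1,p}(\Om)$.

We may also assume that the lines carrying the points $x_i$ converge. Let $V$ be a bounded open set at positive distance from the limit line. For large $n$ we have $u_n=\bar u_n$ in $V$. By (\ref{2.7}), $Q\to0$, so $Z\to0$ uniformly in $V$. Hence (\ref{2.6}) gives
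\[
\lim H(u_n)\ge\liminf\int_VD\ge\frac1p\int_V|\na v|^p .
\]
A line has measure zero, so (ii) follows.
\end{proof}

\section{Estimates on minimax levels}

Throughout this section $[\alpha,\beta]\subset(0,\infty)\setminus\sigma_p$ is a fixed interval. We prove the following result.

\begin{prop}\label{prop3.1}
For every sufficiently small $\de>0$ there are $m\ge2$ and $\ep_0>0$ with the following property. For $0<\ep<\ep_0$ there is a nonincreasing function
\[
c_\ep:[\alpha,\beta]\to[mE-2\de,\,mE+2\de]
\]
such that, at each $\la\in(\alpha,\beta)$ where $c_\ep$ is differentiable, equation (\ref{1.2}) has a solution $u$ with
\[
I_{\la,\ep}(u)=c_\ep(\la),\qquad\|u\|_p^p\le p\,|c_\ep'(\la)| .
\]
\end{prop}

Let $\beta_1>\beta$, the cone $\cO$, the ball $B(z_0,2\rho)\subset\Om$, the $k$-dimensional manifold $\Sigma$ and the map $v$ on $\Sigma$ be given by Lemma \ref{lemB}. If $\beta<\la_1$, then $\cO$ is empty, $\Sigma$ is a point and $v=0$, so these objects can be ignored.

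For large $R$ let $\varphi=c_R(U-U|_{\pa B(0,R)})_+$, where $c_R$ is chosen so that $\int\varphi^q=M$. Then $\varphi\le2U$, and $\varphi\to U$ in $\mathcal D^{1,p}(\R^N)$ as $R\to\infty$. Since $U^{q-1}$ is integrable, H\"older's inequality on a large fixed ball gives $\theta=\theta(N,p)\in(0,1)$ such that, for all large $R$ and all measurable $A$,
\begin{equation}\label{3.1}
\int_A\varphi^q\le\theta M\quad\Longrightarrow\quad\int_A\varphi^{q-1}\le\frac14\int\varphi^{q-1}.
\end{equation}

\begin{lem}\label{lem3.2}
There are $h,c_1>0$ independent of $m$, and numbers $\de_m\to0$, such that the following holds. If $u$ is balanced at $x\in\cC_m$, $u\notin\cO$ and $H(u)\le h$, then
\[
I_\beta(u)\ge mE+c_1H(u)-\de_m,\qquad\int_G|u|^q\le\frac{\theta M}8 .
\]
\end{lem}

\begin{proof}
The complement of $\cO$ is closed in $L^p(\Om)$. So Proposition \ref{prop2.1}(ii) and Lemma \ref{lemB}(a) show, by contradiction, that there are $\de_m\to0$ with
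\[
\frac\beta p\|u\|_p^p\le\frac\beta{\beta_1}H(u)+\de_m
\]
for all balanced $u\notin\cO$ with $H(u)\le1$. By Proposition \ref{prop2.1}(i),
\begin{align*}
I_\beta(u)&=mE+H(u)-\frac\beta p\|u\|_p^p-\frac1q\Big(\int|u|^q-mM\Big)\\
&\ge mE+\Big(1-\frac\beta{\beta_1}\Big)H(u)-CH(u)^{q/p}-\de_m .
\end{align*}
Both assertions follow for small $h$, with $c_1=(1-\beta/\beta_1)/2$.
\end{proof}

Let $0<\de<\min\{E,c_1h\}/10$. Fix $m=2^n$ so large that $\de_m\le\de$ and $1/m<\rho$. We now construct a family of sums of $m$ bubbles.

To each of the $m-1$ words $\tau$ in the letters $\pm1$ of length $|\tau|<n$, the empty word included, attach a unit vector $e_\tau\in\mathbb S^N\subset\R^{N+1}$. To each of the $m$ words $j=(j_1,\dots,j_n)$ attach the sign $-j_n$, an amplitude $t_j\in[0,T]$ and the point
\[
P_j=\sum_{l=1}^n4^{-l}j_l\,e_{(j_1,\dots,j_{l-1})}=(P_j',P_j'')\in\R^N\times\R .
\]
Here $T>1$ is fixed with $T^p/p<T^q/q$. We have
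\begin{equation}\label{3.2}
|P_j|\le\frac13,\qquad|P_j-P_{j'}|\ge4^{-n}\quad\text{for }j\ne j' .
\end{equation}
If $\bar P_\tau$ denotes the mean of $P_j$ over the words $j$ which begin with $\tau$, then
\begin{equation}\label{3.3}
\bar P_{(\tau,1)}-\bar P_{(\tau,-1)}=2\cdot4^{-|\tau|-1}e_\tau .
\end{equation}

For $|\tau|\le n-2$, consider the operation which replaces $e_\tau$ by $-e_\tau$ and exchanges all the data attached to the two subtrees below $\tau$. It only relabels the triples (point, sign, amplitude). These operations generate a finite group $\mathcal W$, the automorphism group of the binary tree of depth $n-1$. The action on $(\mathbb S^N)^{m-1}$ is free: a nontrivial element reverses $e_\tau$ at a shortest word $\tau$ where it exchanges subtrees. Hence
\[
\cP=\big((\mathbb S^N)^{m-1}\times[0,T]^m\big)/\mathcal W
\]
is a compact topological manifold of dimension $N(m-1)+m$. Its boundary is the set where some $t_j$ equals $0$ or $T$. For small $\mu>0$ put $z_j=z_0+\rho P_j'$ and $\mu_j=\mu^{1+P_j''}$, and define $F:\cP\times\Sigma\to W_0^{1,p}(\Om)$ by
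\[
F(\omega,\xi)=v(\xi)+\sum_j(-j_n)\,t_j\,\varphi_{z_j,\mu_j}.
\]

Let $\mu\to0$ with $R$ fixed. The supports of the bubbles are then disjoint from that of $v(\xi)$. By (\ref{3.2}), two bubbles either have disjoint supports or have scales whose ratio tends to $0$ or $\infty$, uniformly in $\omega$. Therefore, uniformly in $(\omega,\xi)$,
\begin{equation}\label{3.4}
F_\pm^q=v_\pm^q+\sum_{j_n=\mp1}(t_j\varphi_{z_j,\mu_j})^q+o(1)\ \text{ in }L^1,\qquad\|F-v\|_p=o(1),
\end{equation}
and $\|F\|^p=\|v\|^p+\|\varphi\|^p\sum t_j^p+o(1)$. The function $M(t^p/p-t^q/q)$ is at most $E$, and it is nonpositive at $t=0$ and $t=T$. Using Lemma \ref{lemB}(b), and taking first $R$ large and then $\mu$ small, we obtain
\begin{equation}\label{3.5}
I_\alpha\circ F\le mE+\de\ \text{ on }\cP\times\Sigma,\qquad I_\alpha\circ F\le(m-1)E+\de\ \text{ on }\pa(\cP\times\Sigma).
\end{equation}
We fix $R$ so large that, in addition, $m(\|\varphi\|^p-M)<ph$.

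Let $\mathbf e=(1,0,\dots,0)\in\mathbb S^N$. Let $\omega_*\in\cP$ be the class of the point where all $e_\tau=\mathbf e$ and all $t_j=1$, and let $x_*\in\cC_m$ consist of the corresponding centres $z_j$.

\begin{lem}\label{lem3.3}
The following holds for all small $\mu$. If $u=F(\omega,\xi)$ is balanced at $x$, $u\notin\cO$ and $H(u)\le h$, then $\omega=\omega_*$ and $x=x_*$.
\end{lem}

\begin{proof}
We argue along an arbitrary sequence of such $(\omega,\xi,x)$ with $\mu\to0$, passing to subsequences freely. The compact set $v(\Sigma)$ lies in $\cO\cup\{0\}$, and $\cO$ is open in $L^p$. Since $u\notin\cO$, (\ref{3.4}) forces $v(\xi)\to0$. We call $(t_j\varphi_{z_j,\mu_j})^q\,dy$ the \emph{mass} of bubble $j$, and $(t_j\varphi_{z_j,\mu_j})^{q-1}dy$ its \emph{charge}. By Lemma \ref{lem3.2} and (\ref{3.4}), the bubbles have total mass at most $\theta M/8+o(1)$ in $G$.

\emph{Step 1. Each ball carries one bubble.} Say that bubble $j$ belongs to $B_i$ if $z_j\in B(x_i,d_i/2)$. If it does not, translate $B_i$ by the distance $2r_i$ towards $z_j$. The translate lies in $B(x_i,d_i/2)\setminus B_i\subset G$. Since $\varphi$ is radially nonincreasing, it carries at least as much of the mass of bubble $j$ as $B_i$ does. For different $i$ the translates are disjoint. So the total mass which the bubbles put in balls to which they do not belong is at most $\theta M/8+o(1)$.

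By (\ref{2.1}) and (\ref{3.4}), some bubble of sign $s_i$ therefore belongs to $B_i$. There are $m$ bubbles and $m$ balls, so exactly one bubble belongs to $B_i$. We relabel it $i$. It has mass at least $M/2$ in $B_i$, so $t_i^q\ge1/2$. Its mass outside $B_i$ is at most $\theta M/4+o(1)\le\theta Mt_i^q$. By (\ref{3.1}), at least three quarters of its total charge
\[
Q_i=t_i^{q-1}\mu_i^{N/q}\int\varphi^{q-1}
\]
lies in $B_i$. Note also that $B_i\subset B(z_0,2\rho)$, where $v(\xi)=0$.

\emph{Step 2. The scales are comparable.} Let $\bar\mu=\max\mu_i$ and $\bar Q=\max Q_i$. We may assume that each $\mu_i/\bar\mu$ converges, and we call bubble $i$ large if the limit is positive. The supports of the other bubbles have measure $o(\bar\mu^N)$, and the integral of $|u|^{q-1}$ over them is $o(\bar Q)$.

If $i\ne j$ are large, then $P_i''-P_j''\to0$, so $|z_i-z_j|$ is bounded below by (\ref{3.2}). If the support of a bubble $j\ne i$ meets $B_i$, then $r_i\to0$, because $|z_j-x_i|\ge4r_i$. Consequently each ball meets the support of at most one large bubble.

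The last condition in (\ref{2.1}), for an index with $Q_i=\bar Q$, now gives $Q\ge(3/4-o(1))\bar Q$. For an index which is not large it would give $Q\le(1/4+o(1))\bar Q$. Hence all the bubbles are large.

\emph{Step 3. Conclusion.} Since $|z_i-z_{i+1}|\le2\ell_i$, the numbers $\ell_i$ and $r_i$ are bounded below. So only bubble $i$ meets $B_i$. The second condition in (\ref{2.1}) gives $z_i-x_i\to0$, and thus the support of bubble $i$ lies in $B_i$. Now (\ref{2.1}) says exactly that
\[
t_i=1,\qquad z_i=x_i,\qquad\mu_1=\dots=\mu_m .
\]
So the points $P_j$ lie on a line parallel to $\mathbf e$, and $e_\tau=\pm\mathbf e$ for all $\tau$ by (\ref{3.3}). Applying an element of $\mathcal W$, we may assume that $e_\tau=\mathbf e$ for $|\tau|\le n-2$. For $|\tau|=n-1$, the points $P_{(\tau,-1)}$ and $P_{(\tau,1)}$ are neighbours on the line. The signs alternate and begin with $+$, so the positive point $P_{(\tau,-1)}$ comes first. Thus $e_\tau=\mathbf e$ for these words too.
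\end{proof}

From now on $\mu$ is fixed and small. Let $\Gamma$ be the set of continuous maps $f:\cP\times\Sigma\to W_0^{1,p}(\Om)$ which are homotopic to $F$, relative to $\pa(\cP\times\Sigma)$, within the set $\{I_\beta<mE+5\de\}$. Since $I_\beta\le I_\alpha$, we have $F\in\Gamma$.

\begin{lem}\label{lem3.4}
For every $f\in\Gamma$ we have $\max I_\beta\circ f\ge mE-\de$.
\end{lem}

\begin{proof}
Eliminating $Q$ by taking consecutive differences, write (\ref{2.1}) as $\Psi(u,x)=0$. The map $\Psi$ is continuous and takes values in $\R^d$, where
\[
d=m+mN+(m-1)=\dim\cP+\dim\cC_m .
\]
Put $Y=\R^d\times L^p(\Om)$ and $Y_0=\{0\}\times(L^p(\Om)\setminus\cO)$. Define
\[
\Phi_f(\omega,\xi,x)=\big(\Psi(f(\omega,\xi),x),\,f(\omega,\xi)\big)\in Y,\qquad\mathcal Z_f=\Phi_f^{-1}(Y_0)\cap\{H\circ f\le h\}.
\]
By Lemma \ref{lem3.2}, it suffices to show that $\mathcal Z_f\ne\emptyset$.

If $u$ ranges over a compact subset of $W_0^{1,p}(\Om)$, then the functions $|u|^q$ are uniformly integrable, so (\ref{2.1}) keeps $x$ in a compact subset of $\cC_m$. Thus $\mathcal Z_f$ is compact. By Lemma \ref{lem3.2} it contains no point with $H\circ f=h$, because $c_1h-\de>5\de$. By Lemma \ref{lem3.2} and (\ref{3.5}), it contains no point with $(\omega,\xi)\in\pa(\cP\times\Sigma)$. So $\mathcal Z_f$ is a compact subset of the $(d+k)$-dimensional manifold $\mathcal U_f$ of interior points with $H\circ f<h$. The image under $\Phi_f$ of the fundamental class in $H_{d+k}(\mathcal U_f,\mathcal U_f\setminus\mathcal Z_f)$ is an element
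\[
\deg f\in H_{d+k}(Y,Y\setminus Y_0)\cong H_k(L^p(\Om),\cO).
\]
It vanishes if $\mathcal Z_f$ is empty. The compactness just proved holds also along a homotopy in the definition of $\Gamma$. Hence $\deg f=\deg F$, as for the usual degree \cite[Chapter VIII]{Do}.

By Lemma \ref{lem3.3}, $\mathcal Z_f$ is contained in the set of $(\omega_*,\xi,x_*)$ with $F(\omega_*,\xi)\notin\cO$. At such points $v(\xi)$ is close to $0$ when $\mu$ is small, so $H\circ F<h$ by the choice of $R$. Thus $\mathcal Z_f$ equals this set. For $(\omega,x)$ near $(\omega_*,x_*)$, the map $\Psi(F(\omega,\xi),x)$ does not depend on $\xi$. Up to positive constants its components are
\[
t_i^q-1,\qquad t_i^q(z_i-x_i),\qquad t_i^{q-1}\mu_i^{N/q}-t_{i+1}^{q-1}\mu_{i+1}^{N/q}.
\]
A vector in the kernel of its differential at $(\omega_*,x_*)$ satisfies $\dot t_i=0$, $\dot z_i=\dot x_i$ and $\dot\mu_i=\dot\mu_{i+1}$. So the last $N$ coordinates of $\dot P_i$ do not depend on $i$. Since $\dot e_\tau\perp\mathbf e$, (\ref{3.3}) gives $\dot e_\tau=0$, and then $\dot x=0$. Thus this map is a local diffeomorphism.

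Finally, deform the second component of $\Phi_F$ linearly from $F$ to $v$. For small $\mu$ it stays in $\cO$ when $\xi\in\pa\Sigma$, by (\ref{3.4}). By the K\"unneth formula, $\deg F$ is the class of $v:(\Sigma,\pa\Sigma)\to(L^p(\Om),\cO)$. This class is not zero, by Lemma \ref{lemB}(c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
Young's inequality gives $I_\la\le I_{\la,\ep}+C\ep$, and $I_{\alpha,\ep}\to I_\alpha$ uniformly on compact sets. So, for small $\ep$ and all $\la\in[\alpha,\beta]$,
\begin{equation}\label{3.6}
I_\beta\le I_{\la,\ep}+\de,\qquad I_{\la,\ep}\circ F\le I_\alpha\circ F+\de .
\end{equation}
Define
\[
c_\ep(\la)=\inf_{f\in\Gamma}\max I_{\la,\ep}\circ f .
\]
This function is nonincreasing. By Lemma \ref{lem3.4}, (\ref{3.5}) and (\ref{3.6}), its values lie in $[mE-2\de,mE+2\de]$, and $I_{\la,\ep}\circ F<mE-3\de$ on $\pa(\cP\times\Sigma)$.

Suppose that $f\in\Gamma$ and $\max I_{\la,\ep}\circ f\le mE+3\de$. Apply to $f$ a deformation which does not increase $I_{\la,\ep}$ and fixes $\{I_{\la,\ep}\le mE-3\de\}$. By (\ref{3.6}), $I_\beta$ stays below $mE+5\de$, so the result is again in $\Gamma$.

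Let $c_\ep$ be differentiable at $\la\in(\alpha,\beta)$. For small $s>0$ choose $f_s\in\Gamma$ with $\max I_{\la-s,\ep}\circ f_s\le c_\ep(\la-s)+s^2$. Then $\max I_{\la,\ep}\circ f_s\to c_\ep(\la)$ as $s\to0$. Let $\mathcal A_s$ be the set of $u$ in the image of $f_s$ with $I_{\la,\ep}(u)\ge c_\ep(\la)-s^2$. For $u\in\mathcal A_s$,
\[
\frac1p\|u\|_p^p=\frac{I_{\la-s,\ep}(u)-I_{\la,\ep}(u)}s\le\frac{c_\ep(\la-s)-c_\ep(\la)}s+2s=|c_\ep'(\la)|+o(1).
\]
By the quantitative deformation lemma \cite[Lemma 2.3]{Wi}, there are $u_s$ with
\[
\dist(u_s,\mathcal A_s)\to0,\qquad I_{\la,\ep}(u_s)\to c_\ep(\la),\qquad I_{\la,\ep}'(u_s)\to0 .
\]
Indeed, otherwise $\mathcal A_s$, and with it the whole image of $f_s$, could be pushed below the level $c_\ep(\la)$. The subcritical functional $I_{\la,\ep}$ satisfies the Palais--Smale condition, so a subsequence of $u_s$ converges to the required solution.
\end{proof}

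\section{Proof of main results}

We use two known facts. First, if $v_n\rightharpoonup v$ in $W^{1,p}_{\rm loc}$ and $\Delta_pv_n$ is bounded in $L^1_{\rm loc}$, then $\na v_n\to\na v$ almost everywhere along a subsequence \cite{BM}. So one can pass to the limit in $\Delta_pv_n$.

Second, a solution $u$ of (\ref{1.2}) with $\ep\ge0$ belongs to $C^1(\bar\Om)$ \cite{GV,Li}. For every $X\in C^1(\bar\Om;\R^N)$ it satisfies the Pohozaev identity \cite{DMS}
\begin{equation}\label{4.1}
\begin{aligned}
\frac1{p'}\int_{\pa\Om}|\na u|^p\,X\cdot\nu={}&\int_\Om|\na u|^{p-2}(DX\,\na u)\cdot\na u\\
&-\int_\Om\dv X\Big(\frac{|\na u|^p-\la|u|^p}p-\frac{|u|^{q-\ep}}{q-\ep}\Big),
\end{aligned}
\end{equation}
where $\nu$ is the outward unit normal.

\begin{proof}[Proof of Theorem \ref{thm1}]
A subsequence converges weakly, and by the first fact the limit solves (\ref{1.1}). Suppose that the limit is zero. Put $q_n=q-\ep_n$, $t_n=\|u_n\|_p\to0$ and $v_n=u_n/t_n$. Then
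\begin{equation}\label{4.2}
-\Delta_pv_n=\la|v_n|^{p-2}v_n+t_n^{q_n-p}|v_n|^{q_n-2}v_n .
\end{equation}

\emph{Step 1. Bounds away from finitely many points.} Let $\zeta\in C_0^\infty(\R^N)$ be nonnegative. Testing (\ref{4.2}) with $\zeta^pv_n$, and using $|u_n|^{(q_n-p)N/p}\le1+|u_n|^q$, we get
\[
\|\zeta v_n\|^p\le C\int(\zeta^p+|\na\zeta|^p)|v_n|^p+C_1\Big(\int_{\supp\zeta}(1+|u_n|^q)\Big)^{p/N}\|\zeta v_n\|^p,
\]
where $C_1=C_1(N,p)$. We may assume that $|u_n|^qdy$ converges weakly to a finite measure. Let $\cS\subset\bar\Om$ be the finite set of its atoms of mass at least $(4C_1)^{-N/p}$. Near any other point the last term can be absorbed. Hence, for bounded open sets $V\Subset V'\Subset\R^N\setminus\cS$ and large $n$,
\begin{equation}\label{4.3}
\|\na v_n\|_{L^p(V)}+\|v_n\|_{L^q(V)}\le C\|v_n\|_{L^p(V')}\le C .
\end{equation}
So we may assume that $v_n\to v$ weakly in $W^{1,p}_{\rm loc}(\R^N\setminus\cS)$ and strongly in $L^p_{\rm loc}(\R^N\setminus\cS)$. We have $\|v\|_p\le1$, and $\zeta v\in W_0^{1,p}(\Om)$ for every smooth $\zeta$ vanishing near $\cS$. By (\ref{4.2}) and (\ref{4.3}),
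\begin{equation}\label{4.4}
-\Delta_pv=\la|v|^{p-2}v\qquad\text{in }\Om\setminus\cS .
\end{equation}

\emph{Step 2. The limit $v$ is zero.} For small $r$ take a smooth $0\le\zeta_r\le1$ which vanishes where $\dist(\cdot,\cS)<r$, equals $1$ where $\dist(\cdot,\cS)>2r$, and satisfies $|\na\zeta_r|\le C/r$. The Caccioppoli inequality for (\ref{4.4}) gives
\[
\int_{\supp\na\zeta_r}|\na v|^p\le Cr^{-p}\int_{\{\dist(\cdot,\cS)<3r\}}|v|^p=o(r^{-p}).
\]
By H\"older's inequality and the assumption $N\ge p^2$,
\begin{equation}\label{4.5}
\int|\na v|^{p-1}|\na\zeta_r|=o\big(r^{(N-p^2)/p}\big)\to0 .
\end{equation}
Let $v^l=\max\{-l,\min\{v,l\}\}$. Testing (\ref{4.4}) with $\zeta_rv^l$ and using (\ref{4.5}), we find $\int\zeta_r|\na v^l|^p\le\la+o(1)$ as $r\to0$. Since $\|\na\zeta_r\|_p\to0$, it follows that $v^l\in W_0^{1,p}(\Om)$ and $\|v^l\|^p\le\la$. Letting $l\to\infty$ gives $v\in W_0^{1,p}(\Om)$. By (\ref{4.5}), equation (\ref{4.4}) holds in all of $\Om$. As $\la\notin\sigma_p$, we conclude that $v=0$.

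By (\ref{4.3}), for every neighbourhood $V$ of $\cS$ we now have
\begin{equation}\label{4.6}
\int_{\Om\setminus V}\big(|\na u_n|^p+|u_n|^p+|u_n|^{q_n}\big)=o(t_n^p).
\end{equation}

\emph{Step 3. The contradiction.} There is a smooth field $X$ with $DX=\mathrm{Id}$ near $\cS$ and $X\cdot\nu\le0$ on $\pa\Om$. To obtain it, cut off the field $y-z$ in a small ball around each $z\in\cS\cap\Om$, and the field $y-z-\nu(z)$ in a small ball around each $z\in\cS\cap\pa\Om$. By (\ref{4.1}), (\ref{4.6}) and the identity $\|u_n\|^p=\la t_n^p+\int|u_n|^{q_n}$,
\begin{align*}
0&\ge\Big(1-\frac Np\Big)\|u_n\|^p+\frac{N\la}pt_n^p+\frac N{q_n}\int|u_n|^{q_n}+o(t_n^p)\\
&=\la t_n^p+\Big(\frac N{q_n}-\frac Nq\Big)\int|u_n|^{q_n}+o(t_n^p)\ge(\la+o(1))t_n^p .
\end{align*}
This is impossible, since $\la>0$ and $t_n>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The open set $(0,\infty)\setminus\sigma_p$ is a countable union of compact intervals, so it suffices to treat one such interval $[\alpha,\beta]$.

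Let $\de>0$ be small, take $m$ and $c_\ep$ from Proposition \ref{prop3.1}, and fix a sequence $\ep_n\downarrow0$. At almost every $\la$ all the functions $c_{\ep_n}$ are differentiable. By Fatou's lemma and monotonicity,
\[
\int_\alpha^\beta\liminf_{n\to\infty}|c_{\ep_n}'(\la)|\,d\la\le\liminf_{n\to\infty}\big(c_{\ep_n}(\alpha)-c_{\ep_n}(\beta)\big)\le4\de .
\]
So $\liminf_n|c_{\ep_n}'(\la)|\le\sqrt\de$ for all $\la$ outside a set $\mathcal N_\de$ of measure at most $4\sqrt\de$.

Let $\la\in(\alpha,\beta)\setminus\mathcal N_\de$. Along a subsequence, Proposition \ref{prop3.1} gives solutions $u_n$ of (\ref{1.2}), with $\ep=\ep_n$, such that
\[
|I_{\la,\ep_n}(u_n)-mE|\le2\de,\qquad\limsup\|u_n\|_p^p\le p\sqrt\de .
\]
They are nonzero. They are bounded in $W_0^{1,p}(\Om)$, because
\[
I_{\la,\ep_n}(u_n)=\Big(\frac1p-\frac1{q-\ep_n}\Big)\big(\|u_n\|^p-\la\|u_n\|_p^p\big).
\]
By Theorem \ref{thm1}, equation (\ref{1.1}) has a solution $u$ with $0<\|u\|_p^p\le p\sqrt\de$.

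Now take $\de=4^{-l}$, $l\to\infty$. By the Borel--Cantelli lemma, almost every $\la\in[\alpha,\beta]$ lies in only finitely many of the sets $\mathcal N_{4^{-l}}$. For such $\la$ we obtain nontrivial solutions $u_l$ of (\ref{1.1}) with $\|u_l\|_p\to0$. A bounded subsequence would tend weakly to zero, contradicting Theorem \ref{thm1} with $\ep_n=0$. Hence $\|u_l\|\to\infty$, and
\[
I_\la(u_l)=\frac1N\big(\|u_l\|^p-\la\|u_l\|_p^p\big)\to\infty .\qedhere
\]
\end{proof}

\appendix

\section{Estimates for $p$-Laplacian potentials}

In this appendix $g\in L^{q'}(\R^N)$ is nonnegative and vanishes outside $B(0,r)$, and $Q=\int g>0$. We let $w\in\mathcal D^{1,p}(\R^N)$ be the solution of $-\Delta_pw=g$, which is positive. Testing with $\min\{w,t\}$ gives $\int_{\{w<t\}}|\na w|^p\le tQ$. By the Sobolev inequality,
\begin{equation}\label{A.1}
\big|\{w\ge\Lambda Q^{1/(p-1)}\}\big|\le C\Lambda^{-N/\ga}\qquad\text{for all }\Lambda>0 .
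\end{equation}

The first lemma says that the flux of $w$ can be made radial far from the source at a small cost.

\begin{lem}\label{lemA1}
For every $\eta>0$ there is $L=L(N,p,\eta)\ge4$ with the following property. For every $g$ as above there is a field $Z$ with $-\dv Z=g$, which equals $|\na w|^{p-2}\na w$ in $B(0,r)$ and $QK$ outside $B(0,Lr)$, and which satisfies
\[
\int|Z|^{p'}\le\int|\na w|^p+\eta Q^{p'}(Lr)^{-\ga}.
\]
\end{lem}

\begin{proof}
The statement is invariant under dilations and under multiplication of $g$ by positive constants. So assume that $Q=1$ and $r=1/L$. Put $W=|\na w|^{p-2}\na w$. We claim that
\begin{equation}\label{A.2}
W\to K\ \text{ in }L^{p'}(\{|y|>1/2\})\quad\text{as }L\to\infty,\text{ uniformly in }g .
\end{equation}

The function $w$ is positive and $p$-harmonic for $|y|>1/L$. By (\ref{A.1}), the Harnack inequality on annuli and the interior gradient estimate,
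\[
w(y)\le C|y|^{-\ga},\qquad|\na w(y)|\le C\frac{w(y)}{|y|}\qquad\text{for }|y|\ge2/L .
\]
The flux of $-W$ through each sphere $|y|=\mathrm{const}\ge2/L$ equals $1$. So the gradient estimate and the Harnack inequality also give $w(y)\ge c|y|^{-\ga}$ there.

Take any sequence of such functions with $L\to\infty$. By the interior $C^{1,\alpha}$ estimates, a subsequence converges in $C^1_{\rm loc}(\R^N\setminus\{0\})$. The limit is $p$-harmonic in $\R^N\setminus\{0\}$, tends to $\infty$ at the origin and tends to $0$ at infinity. Such a function is a multiple of $|y|^{-\ga}$ \cite[Theorem 2.1]{Sc}, and the flux determines the multiple. Now (\ref{A.2}) follows by dominated convergence.

Fix $\chi\in C_0^\infty(B(0,1))$ with $\chi=1$ in $B(0,1/2)$. Then $\int\na\chi\cdot W=1=\int\na\chi\cdot K$. So Bogovskii's operator on the annulus $\{1/2<|y|<1\}$ gives a field $Z_0$, vanishing outside the annulus, with
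\[
\dv Z_0=\na\chi\cdot(W-K)\ \text{ in }\R^N,\qquad\|Z_0\|_{p'}\le C\|\na\chi\cdot(W-K)\|_{p'} .
\]
The field $Z=\chi W+(1-\chi)K-Z_0$ has the required divergence and the required values. By (\ref{A.2}), $\int(|Z|^{p'}-|W|^{p'})\to0$ as $L\to\infty$, uniformly in $g$.
\end{proof}

The second lemma bounds the energy outside the ball by the Sobolev deficit.

\begin{lem}\label{lemA2}
Suppose in addition that $\int g^{q'}=M$ and $\int y\,g^{q'}dy=0$. Then $b:=M-\int|\na w|^p\ge0$, and
\[
\int_{\{|y|>r\}}|\na w|^p\le C(N,p)\big(b+Q^{p'}r^{-\ga}\big).
\]
\end{lem}

\begin{proof}
By scaling we may take $r=1$. We have
\begin{equation}\label{A.3}
\int|\na w|^p=\int gw\le M^{1/q'}\|w\|_q\le M^{1/q'}S^{-1/p}\|\na w\|_p .
\end{equation}
Hence $\int|\na w|^p\le M$ and $\int w^q\le M$. The nonnegative function $g^{q'}/q'+w^q/q-gw$ therefore has integral at most $b$. Since $2gw\le g^{q'}/q'+Cw^q$, it follows that
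\begin{equation}\label{A.4}
\int_Agw\le b+C\int_Aw^q\qquad\text{for every measurable }A .
\end{equation}
Put $J(s)=\int_{\{|y|>s\}}|\na w|^p$. The Sobolev inequality outside a ball gives $\|w\|_{L^q(\{|y|>s\})}^p\le CJ(s)$.

We claim that $J(1/2)\to0$ as $b\to0$, uniformly in $g$. Take a sequence $g_n$ with $b\to0$. By (\ref{A.3}), $w_n$ is an optimizing sequence for the Sobolev inequality. Such sequences are precompact up to translations and dilations \cite{Lions}, and the optimizers are the Aubin--Talenti functions. So, along a subsequence, $w_n-U_n\to0$ in $\mathcal D^{1,p}$ for some $U_n=U_{z_n,\mu_n}$. Then $\int g_nU_n\to M$, and uniform convexity gives $g_n-U_n^{q-1}\to0$ in $L^{q'}$. Since $g_n$ vanishes outside $B(0,1)$, we get that $\mu_n\to0$ and that $z_n$ is bounded. The condition $\int y\,g_n^{q'}=0$ gives $z_n\to0$, and the claim follows.

Let $1/2\le s<t\le1$. Test the equation with $\zeta^pw$, where $\zeta=0$ in $B(0,s)$ and $\zeta=1$ outside $B(0,t)$. With (\ref{A.4}) this gives
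\[
J(t)\le Cb+CJ(s)^{q/p}+\frac C{(t-s)^p}\int_{\{s<|y|<1\}}w^p .
\]
By (\ref{A.1}) and H\"older's inequality, the last integral is at most $C\Lambda^pQ^{p'}+C\Lambda^{-p/\ga}J(s)$. Take for $\Lambda$ a large multiple of $(t-s)^{-\ga}$. By the claim there is $b_0=b_0(N,p)>0$ such that, if $b\le b_0$,
\[
J(t)\le\frac12J(s)+Cb+C(t-s)^{-p-p\ga}Q^{p'} .
\]
Since $J\le M$, the standard iteration lemma \cite[Lemma 6.1]{Gi} yields $J(1)\le C(b+Q^{p'})$. If $b>b_0$, the same bound follows from $J\le M$.
\end{proof}

\section{A linking result}

\begin{lem}\label{lemB}
Let $[\alpha,\beta]\subset(0,\infty)\setminus\sigma_p$. There exist a number $\beta_1>\beta$, an open cone $\cO\subset L^p(\Om)\setminus\{0\}$, a ball $B(z_0,2\rho)\subset\Om$, a compact $k$-dimensional manifold $\Sigma$, possibly with boundary, and a continuous map $v$ from $\Sigma$ to a finite-dimensional space of functions in $C_0^\infty(\Om)$ which vanish in $B(z_0,2\rho)$, such that:
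\begin{itemize}
\item[(a)] $\|u\|^p\ge\beta_1\|u\|_p^p$ for all $u\in W_0^{1,p}(\Om)\setminus\cO$;
\item[(b)] $I_\alpha\circ v\le0$ on $\Sigma$, and $I_\alpha\circ v\le-E$ on $\pa\Sigma$;
\item[(c)] $v(\Sigma)\subset\cO\cup\{0\}$, $v(\pa\Sigma)\subset\cO$, and $v$ represents a nonzero class in $H_k(L^p(\Om),\cO)$.
\end{itemize}
\end{lem}

\begin{proof}
If $\beta<\la_1$, take $\beta_1=\la_1$, $\cO=\emptyset$, $\Sigma$ a point and $v=0$. Otherwise $\alpha>\la_1$. Choose $\alpha_2<\alpha_1<\alpha$ and $\beta<\beta_1<\beta_2$ with $[\alpha_2,\beta_2]\cap\sigma_p=\emptyset$. Fix $z_0\in\Om$ and put
\[
\mathcal K_t=\{u\in W_0^{1,p}(\Om):\|u\|_p=1,\ \|u\|^p\le t\}.
\]
The functional $\|u\|^p$ on $\{\|u\|_p=1\}$ is even, satisfies the Palais--Smale condition, and has no critical value in $[\alpha_2,\beta_2]$. So there is an odd continuous map $\mathcal K_{\beta_2}\to\mathcal K_{\alpha_2}$ (see \cite{PAO}).

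Let $t<t'$. The set $\mathcal K_t$ is compact in $L^p$, and $C_0^\infty(\Om\setminus\{z_0\})$ is dense in $W_0^{1,p}(\Om)$. So, for small $s>0$, $\mathcal K_t$ has a finite symmetric $s$-net in $L^p$ consisting of functions $\psi\in C_0^\infty(\Om\setminus\{z_0\})$ with $\|\psi\|\le t^{1/p}+s$. Send $u$ to the convex combination of these functions with weights proportional to $(s-\|u-\psi\|_p)_+$, and normalize in $L^p$. This is an odd continuous map from a symmetric open neighbourhood of $\mathcal K_t$ in the unit sphere of $L^p$ into $\mathcal K_{t'}$. Its values lie in a finite-dimensional subspace of $C_0^\infty(\Om\setminus\{z_0\})$.

Let $\cO$ be the open cone over the neighbourhood obtained for $(t,t')=(\beta_1,\beta_2)$. Then (a) holds. Compose the normalization in $L^p$, the map for $(\beta_1,\beta_2)$, the map $\mathcal K_{\beta_2}\to\mathcal K_{\alpha_2}$ and the map for $(\alpha_2,\alpha_1)$. We get an odd continuous map $\Theta:\cO\to\mathcal K_{\alpha_1}\cap\mathcal E$, where $\mathcal E\subset C_0^\infty(\Om)$ is a finite-dimensional space whose elements vanish in some ball $B(z_0,2\rho)\subset\Om$. Choose a compact symmetric polyhedron $P\subset\mathcal E$ with
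\[
\mathcal K_{\alpha_1}\cap\mathcal E\subset P\subset\{u:\|u\|^p<\alpha\|u\|_p^p\}\subset\cO .
\]

The map $\Theta|_P:P\to P$ commutes with the free involution $u\mapsto-u$. By equivariant simplicial approximation and the Hopf trace formula, its Lefschetz number is even. If the inclusion $P\subset\cO$ were zero on reduced homology, this number would be odd. So the inclusion is nonzero on $\tilde H_{k-1}$ for some $k\ge1$.

Let $CP$ be the cone over $P$, and let $T_0>0$ be large. The map $(t,u)\mapsto tT_0u$ sends $(CP,P)$ to $(L^p(\Om),\cO)$ and is nonzero on $H_k$. Its image lies in $\cO\cup\{0\}$. We have $I_\alpha\le0$ on this image, and $I_\alpha\le-E$ on $T_0P$. By Thom's theorem \cite{Th}, every class in $H_k(CP,P;\Z_2)$ is represented by a map from a compact manifold with boundary. Composing the two maps gives $v$.
\end{proof}

\end{document}
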